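\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\AC}{\mathcal{AC}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\stash}{Stash}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{step}{Step}

\title[Fibrations, covering radii and the curve complex]{Fibrations of 3-manifolds, covering radii and asymptotic translation length in the curve complex}
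\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a primitive class in a fibered cone of a closed or cusped hyperbolic 3-manifold, and let $\ell(\phi)$ be the asymptotic translation length of its monodromy in the curve complex or the arc complex. We show that $1/\ell(\phi)$ is the covering radius of an explicit polytope, up to an error linear in the Thurston norm, uniformly on the whole cone. It follows that Strenner's description of the accumulation points of normalized translation length, proved for the arc complex and fully-punctured faces, holds for both complexes and all fibered faces. In particular, the upper bound of Baik, Shin and Wu is sharp in every dimension, as they conjectured. We also find the limit distribution of the normalized translation length. Finally, we answer two questions of Strenner in the negative: his bounding function need not be convex, and it need not bound the individual values.
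\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected oriented 3-manifold, possibly closed, whose interior has a complete hyperbolic metric of finite volume. Let $\calF\subset H^1(M;\RR)$ be a fibered face of the unit ball of the Thurston norm $\|\cdot\|$ \cite{Th}. Each primitive integral class $\phi$ in the open cone over $\calF$ determines a fibration of $M$ over the circle. Its fiber $S_\phi$ is connected, has Euler characteristic $-\|\phi\|$ and carries a pseudo-Anosov monodromy $f_\phi$. Fried \cite{Fr82} showed that the entropies of all these monodromies are governed by one convex function on $\inter(\calF)$. This paper is about the corresponding problem for translation lengths in complexes of curves and arcs.

Let $X$ stand for the curve complex $\calC$, the arc and curve complex $\AC$ or, if $\partial M\ne\emptyset$, the arc complex $\calA$. The \emph{asymptotic translation length} of $\phi$ is
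\[
\ell_X(\phi)=\lim_{n\to\infty}\frac{d_X(\alpha,f_\phi^n(\alpha))}{n},
\]
where $\alpha$ is a vertex of $X(S_\phi)$ and $d_X$ is distance in the 1-skeleton. Edges always mean disjointness. So when $X=\calC$, we discard throughout the finitely many classes whose fiber is a one-holed torus or a four-holed sphere.

Fix a rational subspace $\Sigma\subset H^1(M;\RR)$ of dimension $d+1\ge2$ that meets $\inter(\calF)$. We call $\Omega=\calF\cap\Sigma$ a \emph{rational $d$-dimensional slice}; it may be all of $\calF$. For a rational point $\omega\in\inter(\Omega)$, let $\bar\omega$ be the primitive integral class on its ray, and put
\[
\mu_d^X(\omega)=\|\bar\omega\|^{1+\frac1d}\,\ell_X(\bar\omega).
\]
Strenner \cite[Theorem 1.1]{St} determined the accumulation points of the graph of $\mu_d^\calA$ when $\calF$ is \emph{fully-punctured}, that is, when the monodromies have no interior singularities. He proposed removing this hypothesis and passing to the curve complex. We do both, by proving a formula for each individual fibration.

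Let $C=\RR_{\ge0}\Omega$ and $\Lambda=\Sigma\cap H^1(M;\ZZ)$. Let $C^*$ and $\Lambda^*$ be the dual cone and the dual lattice in $\Sigma^*$. A rational class $\phi\in\inter(C)$, viewed as a linear function on $\Sigma^*$, determines a $d$-dimensional polytope and a lattice of rank $d$,
\[
P_\phi=C^*\cap\phi^{-1}(1),\qquad L_\phi=\Lambda^*\cap\phi^{-1}(0).
\]
(We use the notation $P_\phi$ for irrational $\phi$ too.) Their \emph{covering radius} is
\[
\rho(\phi)=\min\{r>0: rP_\phi+L_\phi=\phi^{-1}(r)\}.
\]

\begin{theorem}\label{thm:main}
Let $\calF$ be any fibered face of $M$, let $\Omega$ be a rational slice of $\calF$ and let $X$ be one of the three complexes above. There is a constant $K$ such that
\[
\left|\frac1{\ell_X(\phi)}-\rho(\phi)\right|\le K\|\phi\|
\]
for every primitive integral class $\phi\in\inter(C)$.
\end{theorem}

For instance, if $d=1$ and $C^*$ is spanned by $v_1,v_2\in\Lambda^*\cong\ZZ^2$, then the main term is $\phi(v_1)\phi(v_2)/|\det(v_1,v_2)|$. The order of the error is optimal in general: the example of \cite[Theorem 1.6]{St} has, for each odd $k\ge5$, a class of norm $2k$ with $1/\ell_\calA-\rho=k+1$.

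Since $K$ does not deteriorate near $\partial\calF$, we obtain the order of magnitude of $\ell_\calC$ along every sequence of fibrations.

\begin{corollary}\label{cor:order}
There is a constant $K'$ such that $1/K'\le\rho(\phi)\,\ell_\calC(\phi)\le K'$ for every primitive integral class $\phi\in\inter(C)$.
\end{corollary}

For a $d$-dimensional convex body $P$ and a lattice $L$ of translations of its affine span, let $\theta(P,L)=\vol(rP)/\covol(L)$, where $rP$ is the smallest dilate whose $L$-translates cover its affine span. The number $\vartheta(P)=\inf_L\theta(P,L)\ge1$ is the \emph{lattice covering density} of $P$. Normalize volume on $\Sigma^*$ so that $\Lambda^*$ has covolume 1, and for $\omega\in\inter(C)$ define
\begin{equation}\label{eq:g}
V(\omega)=(d+1)\vol\bigl(C^*\cap\omega^{-1}([0,1])\bigr),\qquad
g(\omega)=\left(\frac{V(\omega)}{\vartheta(P_\omega)}\right)^{1/d}.
\end{equation}

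\begin{theorem}\label{thm:closure}
Let $\calF$, $\Omega$ and $X$ be as in Theorem \ref{thm:main}. The function $g$ is continuous on $\inter(\Omega)$ and tends to infinity at $\partial\Omega$. If $d=1$, the accumulation points of the graph of $\mu_d^X$ in $\Omega\times\RR$ form the graph of $g$. If $d\ge2$, they form the set
\[
\{(\omega,r):\omega\in\inter(\Omega),\ 0\le r\le g(\omega)\}\cup(\partial\Omega\times[0,\infty)).
\]
\end{theorem}

Strenner's theorem is the case where $X=\calA$ and $\calF$ is fully-punctured. We can also say how often each part of this set is approached.

\begin{theorem}\label{thm:distribution}
Choose $\phi$ uniformly at random among the primitive integral classes in $\inter(C)$ of norm at most $T$, and let $\omega_T=\phi/\|\phi\|$. As $T\to\infty$, the pair $(\omega_T,\mu_d^X(\omega_T))$ converges in distribution to
\[
\Bigl(\omega,\ \bigl(V(\omega)/\theta(P_\omega,L)\bigr)^{1/d}\Bigr),
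\]
where $\omega$ is uniformly distributed in $\Omega$ and $L$ is a Haar-random lattice, up to scale, in $\omega^{-1}(0)$.
\end{theorem}

\subsection*{The bounding function}

The function $g$ is the one in \cite[Theorem 6.1]{St}, where $\vartheta$ appears as the minimal occupancy coefficient. Hence Strenner's formula on simplices and his theorem on dependence only on shape \cite[Theorems 1.4 and 1.8]{St} extend to our setting. His constant $O_d$ is the lattice covering density of the $d$-simplex. Thus $O_2=3/2$ by F\'ary \cite{Fa}, and a recent preprint of Xue \cite{Xue} gives $O_3=125/63$.

Strenner proved that $g$ is convex when $\Omega$ is a simplex, which includes the case $d=1$, and asked if it is always convex \cite[Conjecture 1.3]{St}.

\begin{theorem}\label{thm:convex}
For every $d\ge2$, some fully-punctured fibered face has a rational $d$-dimensional slice on which $g$ is not convex.
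\end{theorem}

He also asked if $\mu_d^\calA<g$ at all rational points \cite[Question 1.7]{St}. The answer is no, although a weak inequality survives in dimension one.

\begin{theorem}\label{thm:pointwise}
On every rational 1-dimensional slice, $\mu_1^{\AC}\le g$ at all rational interior points. If the face is fully-punctured, then also $\mu_1^\calA\le g$. On the other hand, there is a fully-punctured face with a rational point $\omega$ such that $\mu_1^\calA(\omega)=g(\omega)$ for a 1-dimensional slice through $\omega$, and $\mu_2^\calA(\omega)>g(\omega)$ for a 2-dimensional slice through $\omega$.
\end{theorem}

\subsection*{Related results}

Gadre and Tsai \cite{GT} proved a lower bound of order $\|\phi\|^{-2}$ for $\ell_\calC(\phi)$. Extending work of Kin and Shin \cite{KS}, Baik, Shin and Wu \cite{BSW} showed that $\mu_d^\calC$ is bounded on compact subsets of $\inter(\Omega)$. They conjectured that for each $d$ the exponent $1+1/d$ is sharp in some example \cite[Conjecture 1]{BSW}. For $d=1$ this follows from \cite{GT}. Baik, Kin, Shin and Wu \cite{BKSW} proved it for $d=2$ by estimating $\ell_\calC$, up to multiplicative constants, along sequences in a fibered cone of the magic manifold. Theorem \ref{thm:closure} proves the conjecture for all $d$, on every slice, and gives the optimal constant.

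Our proof takes its outline from \cite{St}: the stashing sets, their approximation by cones, and the use of Frobenius numbers all come from there. For the arc complex of a fully-punctured face, Theorem \ref{thm:main} can be extracted from the estimates in that paper. The relation between Frobenius numbers and covering radii goes back to Kannan \cite{Kan}. Theorem \ref{thm:distribution} uses the equidistribution theorem with which Marklof \cite{Ma} found the distribution of Frobenius numbers. Our upper bound on $\ell_X$ refines the abelian cover argument of \cite{BSW}.

The main new step is the matching lower bound, Proposition \ref{prop:lower}. It replaces the veering triangulation and the Minsky--Taylor retraction \cite{MT} used in \cite{St}. We assign a height to an arbitrary curve or arc by growing a rectangle along one of its saddle connections. Such rectangles appear in \cite{Gu,MT}. We use the fact that those in a given quadrant are totally ordered, which lets us compare all fibrations using one finite list of rectangles.

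\section{Background}

\subsection{The orbit space}

Fix a primitive integral class $\phi_0\in\inter(C)$, with fiber $S_0$, pseudo-Anosov monodromy $f_0$ and stretch factor $\lambda$. We regard boundary components of fibers as blown-up punctures. Monodromies stretch the horizontal direction. We use the following theorem of Fried \cite[Expos\'e 14]{FLP}; for manifolds with boundary, see Landry \cite[Sections 1, 2.2, 2.4 and Theorem A.7]{La}.

\begin{theorem}[Fried]\label{thm:fried}
The closed convex cone in $H_1(M;\RR)$ generated by the closed orbits of the suspension flow of $f_0$ is dual to $\RR_{\ge0}\calF$. For each primitive integral class $\phi$ in the open cone over $\calF$, the fiber $S_\phi$ can be realized as a cross-section of this flow. Its first return map is the pseudo-Anosov map $f_\phi$, and the invariant foliations of $f_\phi$ and $f_0$ have the same suspensions.
\end{theorem}

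Let $\calO$ be the universal cover of $S_0$, and let $\Gamma\cong\pi_1(M)$ be the group of all lifts to $\calO$ of all powers of $f_0$. Evaluation of cohomology classes gives a surjective homomorphism $\Gamma\to\Lambda^*$, written $\gamma\mapsto[\gamma]$. We abbreviate $\phi([\gamma])$ to $\phi(\gamma)$, and we choose the sign so that $\phi_0(\gamma)=n$ for lifts of $f_0^n$. The surface $\calO$ is the space of flow lines in the universal cover of $M$, so Theorem \ref{thm:fried} has the following consequences.

\begin{enumerate}
\item[(F1)] $C^*$ is the closed convex cone generated by the classes $[\gamma]$ such that $\phi_0(\gamma)>0$ and $\gamma$ has a fixed point in $\calO$.
\item[(F2)] For each primitive integral $\phi\in\inter(C)$, we have $S_\phi=\calO/\ker(\phi|_\Gamma)$. The lifts of $f_\phi^k$ are the elements $\gamma$ with $\phi(\gamma)=k$. The lifts to $\calO$ of the unmeasured invariant foliations do not depend on $\phi$.
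\end{enumerate}

\subsection{Flat geodesics}

The measured foliations of $f_\phi$ give a singular flat metric $q_\phi$ on $\inter(\calO)$. Its completion is CAT(0) and has one added point, called a \emph{puncture}, for each component of $\partial\calO$. Punctures and cone points are \emph{singular}; the other points are \emph{regular}. Every point is within bounded distance of a singular point. A \emph{saddle connection} is a straight segment with singular endpoints and regular interior. It is never horizontal or vertical.

A \emph{flat geodesic} of an arc in $S_\phi$ is the geodesic between the punctures at the two ends of a lift. A flat geodesic of a curve is an axis of a deck transformation representing it. Every vertex of $\AC(S_\phi)$ has a flat geodesic containing a saddle connection, since a closed regular geodesic can be moved to the boundary of its cylinder. Lifts of $f_\phi$ are affine and preserve geodesics. See \cite[Section 2]{MT} for this background. The next lemma is also standard.

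\begin{lemma}\label{lem:cross}
If two vertices of $\AC(S_\phi)$ are equal or disjoint, then their flat geodesics do not cross transversely at a regular point.
\end{lemma}

\begin{proof}
Suppose that flat geodesics $a$ and $b$ cross transversely at a regular point $x$. By convexity, $a\cap b=\{x\}$. At each puncture in the interior of $a$ or $b$, make a detour at distance $\varepsilon$ from the puncture. Each geodesic is compact or periodic, so it keeps a definite distance from the punctures it misses. Thus for small $\varepsilon$, the two new paths still meet only at $x$.

Identify $\inter(\calO)$ with the hyperbolic plane, using a complete finite-area metric on $\inter(S_\phi)$. The new paths have the same ideal endpoints as lifts of the hyperbolic geodesics representing the two vertices. These four endpoints are distinct. Indeed, a common parabolic endpoint would be a second point of $a\cap b$. A common hyperbolic endpoint would give a nontrivial deck transformation preserving $a$ and $b$, and hence fixing $x$. As the paths cross exactly once, their endpoints are linked. So the hyperbolic geodesics cross, a contradiction.
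\end{proof}

\subsection{Rectangles}

By a \emph{leaf} we mean a horizontal or vertical leaf in the regular part of $\inter(\calO)$. A \emph{rectangle} is an open subset of the regular part isometric to a Euclidean rectangle with horizontal and vertical sides. By (F2), all the metrics $q_\phi$ have the same rectangles, and $\Gamma$ permutes them. Widths and heights are measured in $q_{\phi_0}$ unless we say otherwise.

Let $I(Q)$ and $J(Q)$ be the intervals of vertical and of horizontal leaves that meet a rectangle $Q$. We identify $Q$ with $I(Q)\times J(Q)$. Rectangles are convex and two distinct leaves meet at most once, so
\[
Q\cap Q'=(I(Q)\cap I(Q'))\times(J(Q)\cap J(Q')).
\]
Write $Q\preceq Q'$ if $I(Q)\subset I(Q')$ and $J(Q')\subset J(Q)$. Write $Q\prec Q'$ if both inclusions are relatively compact. These relations are transitive and $\Gamma$-invariant, and a chain of them containing one $\prec$ gives $\prec$.

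\begin{lemma}\label{lem:diagonals}
If $Q\prec Q'$, then for every $\phi$, each $q_\phi$-diagonal of $Q$ crosses each $q_\phi$-diagonal of $Q'$ transversely at a regular point.
\end{lemma}

\begin{proof}
The diagonals are the graphs of bijections $J(Q)\to I(Q)$ and $I(Q')\to J(Q')$ that are affine for the measures of $q_\phi$. The composition $I(Q')\to J(Q')\subset J(Q)\to I(Q)$ is an affine contraction of $I(Q')$ into a compact subinterval. Its fixed point gives the crossing.
\end{proof}

\subsection{Markov partitions}

Choose a Markov partition for $f_0$ \cite[Expos\'es 9--11]{FLP}, and lift the interiors of its members to rectangles $R_1,\dots,R_m$. Call $\gamma R_i$ a \emph{box} of \emph{level} $\phi_0(\gamma)$; formally, a box is the pair $(\gamma,i)$. The boxes of a given level are disjoint, and their closures form a locally finite cover of $\calO$. The Markov property says that $R_i\preceq\gamma R_j$ whenever $\phi_0(\gamma)=1$ and $R_i$ meets $\gamma R_j$.

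Let $\Delta$ be the finite directed graph on $\{1,\dots,m\}$ with an edge from $i$ to $j$, labeled $\gamma$, for each such intersection. It is strongly connected because $f_0$ is transitive. The label of a path is the product of the labels of its edges, and the \emph{drift} of the path is the class of its label in $\Lambda^*$.

If a path from $i$ to $j$ has label $\gamma$, then $R_i\preceq\gamma R_j$. Conversely, if $R_i$ meets $\gamma R_j$ and $\phi_0(\gamma)\ge0$, then $\gamma$ labels a possibly empty path from $i$ to $j$. To find it, take a generic point of the intersection and list the boxes containing it at the intermediate levels.

\section{Estimating the stashing sets}

Adapting a definition from \cite{St}, we associate to two rectangles the set
\[
\stash(Q,Q')=\{[\gamma]:\gamma\in\Gamma,\ Q\prec\gamma Q'\}\subset\Lambda^*.
\]
This section proves the following two estimates. Part (ii) is close to the proposition in \cite[Section 4]{BSW}.

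\begin{proposition}\label{prop:stash}
\leavevmode
\begin{enumerate}
\item[(i)] For any rectangles $Q,Q'$ there is $v\in\Sigma^*$ such that
\[
\Lambda^*\cap(v+C^*)\subset\stash(Q,Q').
\]
\item[(ii)] For any open set $U\subset\calO$ with compact closure there is $v\in C^*$ such that
\[
\{[\gamma]:U\cap\gamma U\ne\emptyset\}\subset(-v+C^*)\cup(v-C^*).
\]
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:boxes}
For every rectangle $Q$ there are boxes with $R^-\prec Q\prec R^+$.
\end{lemma}

\begin{proof}
The horizontal sides of the boxes of level $-n$ project to at most $2m$ segments of length $O(\lambda^{-n})$ in the compact flat surface obtained by completing $\inter(S_0)$. Along a subsequence, these segments converge to a finite set $Z$. Choose a vertical leaf through $Q$ that does not end at a singular point and avoids both the preimage of $Z$ and the vertical sides of all boxes. Only countably many leaves are excluded.

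Let $s$ be a compact segment of this leaf extending beyond $Q$ at both ends. For large $n$ in the subsequence, $s$ misses the boundaries of the boxes of level $-n$, so it lies in one such box $R^-$. Then $J(Q)$ is relatively compact in $J(R^-)$. The width of $R^-$ tends to zero, so eventually $I(R^-)$ is relatively compact in $I(Q)$. The construction of $R^+$ is symmetric.
\end{proof}

Let $\calB\subset\Lambda^*$ be the finite set of drifts of simple cycles of $\Delta$.

\begin{lemma}\label{lem:generate}
The set $\calB$ generates the group $\Lambda^*$.
\end{lemma}

\begin{proof}
Let $G$ be the subgroup generated by $\calB$. It contains the drift of every closed path. By strong connectivity, there are $c_i\in\Lambda^*/G$ such that each path from $i$ to $j$ has drift $c_j-c_i$ modulo $G$. Give the box $\gamma R_i$ the color $[\gamma]-c_i\in\Lambda^*/G$. Then intersecting boxes have the same color.

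Suppose that two boxes $R,R'$ meet a rectangle $Q$. Consider the rectangles
\[
Q_1=(I(Q)\cap I(R))\times J(Q),\qquad Q_2=I(Q)\times(J(Q)\cap J(R')).
\]
Lemma \ref{lem:boxes} gives boxes with $R^-\prec Q_1\preceq Q_2\prec R^+$. Consecutive members of the list $R,R^-,R^+,R'$ intersect, so $R$ and $R'$ have the same color.

The colors therefore define a locally constant function on the regular part of $\inter(\calO)$. That set is connected, so all boxes have the same color. But $\gamma$ shifts colors by $[\gamma]$. Hence $[\gamma]\in G$ for all $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stash}]
Let $D$ be the convex cone generated by $\calB$. Note that $\phi_0$ is positive on $D-\{0\}$.

\setcounter{step}{0}
\begin{step}[Overlaps stay near $\pm D$]
The set $U$ in (ii) meets finitely many boxes of level 0. A generic point of $U\cap\gamma U$ lies in $R\cap\gamma R'$ for two of them. So $[\gamma]$ or $-[\gamma]$ differs from the drift of a path by an element of a fixed finite set. Every path decomposes into simple cycles and a simple path. Hence there is a finite set $E$ such that
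\begin{equation}\label{eq:overlap}
U\cap\gamma U\ne\emptyset\quad\Longrightarrow\quad[\gamma]\in(E+D)\cup-(E+D).
\end{equation}
\end{step}

\begin{step}[$D=C^*$]
If $\gamma$ has a fixed point and $\phi_0(\gamma)>0$, then applying \eqref{eq:overlap} to the powers of $\gamma$ gives $[\gamma]\in D$. So $C^*\subset D$ by (F1).

Conversely, let $\gamma$ label a cycle at $i$. The rectangles $\gamma^nR_i$, $n\in\ZZ$, form a chain for $\preceq$, so any finitely many of them intersect. Their closures in $\calO$ therefore have a nonempty, compact, $\gamma$-invariant intersection. It has flat diameter zero, so it is a point or lies in a boundary line. In the second case $\gamma$ preserves the orientation of the line and fixes the extreme points of the intersection. In both cases $[\gamma]\in C^*$ by (F1).
\end{step}

\begin{step}[Conclusion]
For (ii), choose $v\in C^*$ with $v+E\subset C^*$.

For (i), Lemma \ref{lem:boxes} gives $Q\prec\alpha R_i$ and $\beta R_j\prec Q'$ for some $\alpha,\beta\in\Gamma$. If $\gamma$ labels a path from $i$ to $j$, then $Q\prec\alpha\gamma\beta^{-1}Q'$. Fix such a path visiting every vertex. Any simple cycles can be inserted into it, so $\stash(Q,Q')$ contains a translate of the monoid generated by $\calB$. When a finite set generates a lattice as a group, the monoid it generates contains all lattice points in some translate of the cone it generates \cite[Lemma 4.1]{St}. Now apply Lemma \ref{lem:generate} and Step 2.\qedhere
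\end{step}
\end{proof}

\section{Asymptotic translation length via Frobenius numbers}

In this section, $\phi$ ranges over the primitive integral classes in $\inter(C)$. For $v\in\Sigma^*$, define
\[
\Frob(\phi,v)=\max\bigl(\ZZ-\phi(\Lambda^*\cap(v+C^*))\bigr).
\]
The maximum exists by Lemma \ref{lem:frob} below.

\subsection{Extremal rectangles}

A \emph{quadrant} is a sector at a singular point between a horizontal separatrix and an adjacent vertical one. Consider the rectangles that have a corner at the singular point and occupy this sector. Call one of them \emph{extremal} if no other is both strictly wider and strictly taller. This can be expressed by inclusions between the intervals $I(\cdot)$ and $J(\cdot)$, so it means the same for all the metrics $q_\phi$.

\begin{lemma}\label{lem:extremal}
Every saddle connection of $q_\phi$ contains a $q_\phi$-diagonal of an extremal rectangle.
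\end{lemma}

\begin{proof}
Let $a,b>0$ be the $q_\phi$-width and $q_\phi$-height of the saddle connection. In the quadrant where it starts, there is a rectangle of $q_\phi$-size $ta\times tb$ for small $t>0$. There is none for $t>1$, as it would contain the other endpoint. Rectangles are open, so the union of this increasing family is its largest member. That member is extremal, since otherwise $t$ could be increased.
\end{proof}

\begin{lemma}\label{lem:finite}
There are finitely many pairs of rectangles $(Q_j^-,Q_j^+)$ such that every extremal rectangle $Q$ satisfies
\begin{equation}\label{eq:sandwich}
\gamma Q_j^-\preceq Q\preceq\gamma Q_j^+
\end{equation}
for some $j$ and some $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The map $f_0$ permutes the finitely many quadrants of $S_0$. So there are finitely many $\Gamma$-orbits of quadrants, and a representative of the $j$th orbit is preserved by some $\tau_j$ with $\phi_0(\tau_j)>0$. Let $Q_j^-$ be the largest square in this quadrant, which is extremal, and let $Q_j^+=\tau_jQ_j^-$.

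We may assume that $Q$ belongs to this quadrant. Any two extremal rectangles in a quadrant are comparable under $\preceq$: if one is strictly wider, it cannot be strictly taller. As $n$ increases, the width of $\tau_j^nQ_j^-$ grows exponentially and its height decays exponentially. Hence there is a largest integer $n$ with $\tau_j^nQ_j^-\preceq Q$. By comparability, $Q\preceq\tau_j^{n+1}Q_j^-$. Take $\gamma=\tau_j^n$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{prop:lower}
There is $v_1\in\Sigma^*$ such that $1/\ell_X(\phi)\le\Frob(\phi,v_1)$ for all $\phi$.
\end{proposition}

\begin{proof}
A finite intersection of translates of $C^*$ contains a translate of $C^*$. So Proposition \ref{prop:stash}(i) gives $v_1$ with
\[
\Lambda^*\cap(v_1+C^*)\subset\stash(Q_j^+,Q_{j'}^-)\quad\text{for all }j,j'.
\]
Fix $\phi$ and put $w=\Frob(\phi,v_1)$. Let $\alpha$ be a vertex of $\AC(S_\phi)$. Call $\phi(\gamma)$ a \emph{height} of $\alpha$ if some flat geodesic of $\alpha$ contains a diagonal of a rectangle $Q$ satisfying \eqref{eq:sandwich} for this $\gamma$ and some $j$. Every vertex has a height, by Lemmas \ref{lem:extremal} and \ref{lem:finite}. If $h$ is a height of $\alpha$, then $h+n$ is a height of $f_\phi^n(\alpha)$, by (F2).

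We claim that heights $h,h'$ of equal or disjoint vertices $\alpha,\alpha'$ satisfy $h'-h\le w$. Let $(Q,\gamma,j)$ and $(Q',\gamma',j')$ be the data defining them, and suppose that $h'-h>w$. By the definition of $w$, there is $\delta\in\Gamma$ with $\phi(\delta)=h'-h$ and $Q_j^+\prec\delta Q_{j'}^-$. Put $\eta=\gamma\delta(\gamma')^{-1}$. Then $\phi(\eta)=0$, so $\eta$ is a deck transformation over $S_\phi$, and
\[
Q\preceq\gamma Q_j^+\prec\gamma\delta Q_{j'}^-=\eta\gamma'Q_{j'}^-\preceq\eta Q'.
\]
By Lemma \ref{lem:diagonals}, a flat geodesic of $\alpha$ crosses one of $\alpha'$. This contradicts Lemma \ref{lem:cross} and proves the claim.

Take a shortest path from $\alpha$ to $f_\phi^n(\alpha)$ in $X(S_\phi)$. Choose heights for its vertices, using $h$ and $h+n$ at the ends. The claim gives $n\le w\,d_X(\alpha,f_\phi^n(\alpha))$. Divide by $n$ and let $n\to\infty$.
\end{proof}

\subsection{The upper bound}

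\begin{lemma}\label{lem:U}
There is an open set $U\subset\calO$ with compact closure whose image in $S_\phi$ contains a vertex of $X(S_\phi)$ for every $\phi$.
\end{lemma}

\begin{proof}
Let $X$ be $\calC$ or $\AC$ and let $\partial M$ be empty, or let $X=\calC$ with $M$ arbitrary. Choose noncommuting elements $\nu_1,\nu_2$ of the commutator subgroup of $\pi_1(S_0)$. They lie in the kernel of every $\phi$. Let $U$ be connected and contain $x,\nu_1x,\nu_2x$ for some interior point $x$. The image of $U$ in $S_\phi$ contains a compact connected subsurface $Y\subset\inter(S_\phi)$ carrying a nonabelian subgroup of $\pi_1(S_\phi)$. If a component of $\partial Y$ is essential and nonperipheral, we are done. Otherwise each component cuts off a disk or a boundary collar, which cannot contain $Y$. Then every curve of $S_\phi$ can be isotoped into $Y$.

In the remaining cases $\partial M\ne\emptyset$, and it suffices to find an arc. Let $U$ contain a path between two different components of $\partial\calO$. Its image in $S_\phi$ is not homotopic into the boundary relative to its endpoints. Put this image in general position and take a thin regular neighborhood $Y$, meeting $\partial S_\phi$ in two intervals. In $Y$, choose a simple arc between the intervals, and simple arcs from the first interval to itself that generate $\pi_1(Y)$. Our path is homotopic to a concatenation of these arcs, their inverses and paths in the intervals. So one of the arcs is essential.
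\end{proof}

\begin{proposition}\label{prop:upper}
There is $v_2\in C^*$ such that
\[
1/\ell_X(\phi)\ge\Frob(\phi,-v_2)-\phi(v_2)\quad\text{for all }\phi.
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:stash}(ii) to the set $U$ of Lemma \ref{lem:U} to get $v_2$. Put $k=\Frob(\phi,-v_2)$. We may assume that $k>\phi(v_2)\ge0$, since otherwise there is nothing to prove. Then $\phi$ does not take the value $k$ at any lattice point of $-v_2+C^*$ or of $v_2-C^*$. Hence $U\cap\gamma U=\emptyset$ whenever $\phi(\gamma)=k$. By (F2), the image of $U$ in $S_\phi$ is disjoint from its image under $f_\phi^k$. So $f_\phi^k$ moves some vertex a distance at most 1, and $\ell_X(\phi)\le1/k$.
\end{proof}

\section{Lemmas on lattice coverings}

\subsection{Frobenius numbers and covering radii}

The first two lemmas restate the argument of \cite[Lemma 5.4]{St} in the form we need.

\begin{lemma}\label{lem:frob}
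For each $v\in\Sigma^*$ there is $K_v$ such that $|\Frob(\phi,v)-\rho(\phi)|\le K_v\|\phi\|$ for all primitive integral $\phi\in\inter(C)$.
\end{lemma}

\begin{proof}
The set $W=C^*+L_\phi$ satisfies $W+C^*=W$, and it contains $\phi^{-1}(r)$ exactly when $r\ge\rho(\phi)$. Every integer equals $\phi(x)$ for some $x\in\Lambda^*$. This integer lies in $\phi(\Lambda^*\cap(v+C^*))$ if and only if $x-v\in W$. In particular, all integers at least $\rho(\phi)+\phi(v)$ do.

Fix a translate $B\subset C^*$ of a closed fundamental parallelepiped of $\Lambda^*$. Given $r<\rho(\phi)$, choose $y\notin W$ with $\phi(y)=r$. Then $y-B$ misses $W$. There is a lattice point $x\in v+y-B$, and it satisfies $x-v\notin W$. Letting $r\to\rho(\phi)$, we find
\[
\rho(\phi)+\phi(v)-\max_B\phi\le\Frob(\phi,v)<\rho(\phi)+\phi(v).
\]
Both $|\phi(v)|$ and $\max_B\phi$ are at most a constant times $\|\phi\|$.
\end{proof}

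\begin{lemma}\label{lem:volume}
If $\phi\in\inter(C)$ is primitive integral and $\omega=\phi/\|\phi\|$, then
\[
V(\omega)=\|\phi\|^{d+1}\frac{\vol(P_\phi)}{\covol(L_\phi)},\qquad
\rho(\phi)=\|\phi\|^{1+\frac1d}\left(\frac{\theta(P_\omega,L_\omega)}{V(\omega)}\right)^{1/d}.
\]
\end{lemma}

\begin{proof}
Extend a basis of $L_\phi$ to a basis of $\Lambda^*$ by a vector on which $\phi$ is 1. In these coordinates $C^*\cap\phi^{-1}([0,1])$ is a pyramid of height 1 over $P_\phi$, so $V(\phi)=\vol(P_\phi)/\covol(L_\phi)$. The first formula follows by scaling. The second follows from $\theta(P_\omega,L_\omega)=\theta(P_\phi,L_\phi)=\rho(\phi)^dV(\phi)$.
\end{proof}

We will use three elementary properties of covering densities. First, $\theta$ and $\vartheta$ are continuous, because a body near $P$ is trapped between two nearly equal homothetic copies of $P$, and a lattice near $L$ is the image of $L$ under a linear map near the identity. Second, $\vartheta$ is bounded in terms of $d$, because by John's theorem every convex body contains a parallelepiped with a definite fraction of its volume. Third, $\theta=1$ if $d=1$, while $\theta(P,\cdot)$ is unbounded if $d\ge2$, as one sees by shrinking one basis vector of a lattice.

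\subsection{Equidistribution}

Let $\calL_d$ be the space of lattices of covolume 1 in $\RR^d$, with its invariant probability measure. It is connected, and the measure has full support. For a primitive vector $(a,n)\in\ZZ^d\times\ZZ_{>0}$, put
\[
L(a,n)=n^{-1/d}\{z\in\ZZ^d:a\cdot z\equiv0\bmod n\}\in\calL_d.
\]
The following is Marklof's theorem \cite{Ma}, in the form given in \cite[Theorem 3]{MS}. For $d=1$ it is the classical count of primitive vectors.

\begin{theorem}\label{thm:marklof}
Let $\mathcal D\subset\{x\in\RR^{d+1}:0<x_1,\dots,x_d\le x_{d+1}\}$ be a bounded set whose boundary has measure zero. For every bounded continuous function $h$ on $\calL_d$,
\[
\lim_{T\to\infty}\frac1{T^{d+1}}\sum_{(a,n)\in T\mathcal D\ \mathrm{primitive}}h(L(a,n))=\frac{\vol(\mathcal D)}{\zeta(d+1)}\int_{\calL_d}h.
\]
\end{theorem}

\subsection{Tilting a cube}

For small $|t|$, consider the polytope
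\[
Z_t=\{x\in\RR^d:|x_i|\le1-t(x_1+\dots+x_d)\text{ for all }i\}.
\]
The cube $Z_0$ tiles, so $\vartheta(Z_0)=1$. The next lemma shows that $\vartheta(Z_t)$ has a corner at $t=0$.

\begin{lemma}\label{lem:cube}
If $d\ge2$, then $\liminf_{t\to0}(\vartheta(Z_t)-1)/|t|>0$.
\end{lemma}

\begin{proof}
Otherwise there are nonzero $t_k\to0$ and lattices $L_k$ such that $Z_{t_k}+L_k=\RR^d$ and $\vol(Z_{t_k})/\covol(L_k)=1+o(|t_k|)$. The covering property bounds the successive minima of $L_k$ from above, and $\covol(L_k)\to2^d$. By Minkowski's second theorem and Mahler's criterion, we may assume that $L_k\to L$. The $L$-translates of $Z_0$ cover with density 1, so they tile. Haj\'os's theorem \cite{Ha} says that every lattice tiling by cubes has two cubes sharing a whole facet. After permuting coordinates, we thus have $2e_1\in L$. Choose $v_k\in L_k$ with $v_k\to2e_1$.

The set $B=[\frac12,\frac32]\times[-\frac12,\frac12]^{d-1}$ lies in the interior of $Z_0\cup(Z_0+2e_1)$, so it misses all other tiles. Fix a large $k$ and write $t=t_k$, $v=v_k$. Then $B$ is covered by $Z_t$ and $Z_t+v$. Put $\sigma=x_2+\dots+x_d$. Within $B$, these two polytopes are given by
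\[
x_1\le\frac{1-t\sigma}{1+t}\qquad\text{and}\qquad x_1\ge c+\frac{t\sigma}{1-t},
\]
where $c$ is a constant close to 1. The first bound minus the second has the form $b-2t\sigma/(1-t^2)$. Since $B$ is covered, this is nonnegative on $[-\frac12,\frac12]^{d-1}$. Taking $\sigma=\pm\frac12$ gives $b\ge|t|$. As $\sigma$ has mean zero, we obtain $\vol(Z_t\cap(Z_t+v))\ge b\ge|t|$.

Subtracting $v$ repeatedly moves any point of $Z_t$ into $Z_t\setminus(Z_t+v)$. So the $L_k$-translates of this smaller set still cover, and $\covol(L_k)\le\vol(Z_t)-|t|$. This contradicts the choice of $L_k$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:lower} and \ref{prop:upper},
\[
\Frob(\phi,-v_2)-\phi(v_2)\le\frac1{\ell_X(\phi)}\le\Frob(\phi,v_1),
\]
where $v_1$ and $v_2$ do not depend on $\phi$. By Lemma \ref{lem:frob}, both outer terms are $\rho(\phi)+O(\|\phi\|)$.
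\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:order}]
By \cite[Theorem 3.1]{BKSW}, the product $\|\phi\|\,\ell_\calC(\phi)$ is bounded on the fibered cone. So Theorem \ref{thm:main} gives $\rho(\phi)=O(1/\ell_\calC(\phi))$. For the reverse bound, it suffices to prove that $\|\phi\|=O(\rho(\phi))$.

Let $k=\lfloor\rho(\phi)\rfloor+1$. Choose $x\in\Lambda^*$ with $\phi(x)=k$ and $p\in\inter(C^*)$ with $\phi(p)=k-\rho(\phi)$. Then $x-p\in C^*+L_\phi$, so after translating by $L_\phi$ we have $x\in\inter(C^*)$. Let $\psi_1,\dots,\psi_s\in\Lambda-\{0\}$ generate $C$, and write $\phi=\sum t_i\psi_i$ with $t_i\ge0$. Each $\psi_i(x)$ is a positive integer, so
\[
\rho(\phi)+1\ge\phi(x)\ge\sum t_i\ge\|\phi\|/\max_i\|\psi_i\|.
\]
This suffices, since $\rho>0$ and only finitely many classes have norm below any given bound.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:closure} and \ref{thm:distribution}]
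We first express $\mu_d^X$ in terms of a continuous function on $\inter(\Omega)\times\calL_d$.

\setcounter{step}{0}
\begin{step}[Coordinates]
Extend a primitive vector in $\inter(C^*)$ to a basis of $\Lambda^*$. Add large multiples of it to the other vectors, so that the whole basis lies in $\inter(C^*)$. Then replace the last vector by the sum of all of them. In the dual coordinates, $\inter(C)\subset\{0<x_1,\dots,x_d\le x_{d+1}\}$.

Let $\pi\colon\Sigma^*\to\RR^d$ forget the last coordinate. It is an affine isomorphism on each level set of each $\omega\in\inter(\Omega)$. If $\bar\omega=(a,n)$, then $\pi(L_\omega)=n^{1/d}L(a,n)$. Define the positive continuous function
\[
F(\omega,L)=\bigl(V(\omega)/\theta(\pi(P_\omega),L)\bigr)^{1/d}
\]
on $\inter(\Omega)\times\calL_d$. We have $\sup_LF(\omega,L)=g(\omega)$. Theorem \ref{thm:main} and Lemma \ref{lem:volume} give
\begin{equation}\label{eq:mu}
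\left|\frac1{\mu_d^X(\omega)}-\frac1{F(\omega,L(\bar\omega))}\right|\le K\|\bar\omega\|^{-1/d}.
\end{equation}
The right side tends to zero along any sequence of distinct rational points.
\end{step}

\begin{step}[The limit distribution]
Apply Theorem \ref{thm:marklof} to the sets $\{t\omega:0<t\le1,\ \omega\in A\}$, where $A\subset\inter(\Omega)$ has boundary of measure zero. Their volumes are proportional to the volumes of the sets $A$. So $(\omega_T,L(\bar\omega_T))$ converges in distribution to the product of the uniform measure on $\Omega$ and the invariant measure on $\calL_d$. The error in \eqref{eq:mu} tends to zero in probability. Since $F$ is positive and continuous, Theorem \ref{thm:distribution} follows.
\end{step}

\begin{step}[Accumulation points over the interior]
The product measure has full support. So each $(\omega,L)$ is the limit of pairs $(\omega_k,L(\bar\omega_k))$ with distinct rational $\omega_k$. By \eqref{eq:mu}, $(\omega,F(\omega,L))$ is an accumulation point of the graph.

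If $d=1$, then $F=g$, and \eqref{eq:mu} shows that there are no other accumulation points over $\inter(\Omega)$. If $d\ge2$, the values of $F(\omega,\cdot)$ form an interval with infimum 0 and supremum $g(\omega)$. So all points of $\{\omega\}\times[0,g(\omega)]$ are accumulation points. The function $g$ is continuous because $V$ and $\vartheta$ are. Together with $F\le g$ and \eqref{eq:mu}, this excludes accumulation points above its graph.
\end{step}

\begin{step}[Accumulation points over the boundary]
If $\omega_0\in\partial\Omega$, the convex set $C^*\cap\omega_0^{-1}([0,1))$ is unbounded and has nonempty interior, so its volume is infinite. By Fatou's lemma, $V(\omega)\to\infty$ as $\omega\to\omega_0$. Since $\vartheta$ is bounded, $g(\omega)\to\infty$. If $d=1$, then \eqref{eq:mu} gives $\mu_1^X(\omega)\to\infty$, and there is no accumulation point over $\omega_0$. If $d\ge2$, the ray $\{\omega_0\}\times[0,\infty)$ lies in the closure of the set found in Step 3.\qedhere
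\end{step}
\end{proof}

\section{Rotation sets and two examples}

\subsection{Slices through a given fibration}

Let $\phi$ be a primitive class with fiber $S$ and monodromy $f$. Take an $f$-invariant surjection $\xi\colon\pi_1(S)\to\ZZ^d$, the corresponding cover $\tilde S$ and a lift $\tilde f$. The maps $z^{-1}\tilde f^n$, where $z$ is a deck transformation, form a quotient of $\pi_1(M)$. We identify it with $\ZZ^d\times\ZZ$ using the coordinates $(z,n)$. This quotient is the lattice $\Lambda^*$ of a rational $d$-dimensional slice through $\omega=\phi/\|\phi\|$, and every such slice arises in this way.

Write $P_\phi=P\times\{1\}$. Since $L_\phi=\ZZ^d$, Lemma \ref{lem:volume} gives
\begin{equation}\label{eq:ratio}
\frac{\mu_d^X(\omega)}{g(\omega)}=\ell_X(\phi)\left(\frac{\vartheta(P)}{\vol(P)}\right)^{1/d}.
\end{equation}
The polytope $P$ is the rotation set of $\tilde f$, in the following sense.

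\begin{lemma}\label{lem:rotation}
Let $u\colon\tilde S\to\RR^d$ be $\ZZ^d$-equivariant and bounded on compact sets. For every linear function $\eta$ on $\RR^d$,
\[
\max_P\eta=\lim_{n\to\infty}\frac1n\sup_{x\in\tilde S}\eta\bigl(u(\tilde f^nx)-u(x)\bigr).
\]
The limit is the same if $x$ ranges over a dense subset.
\end{lemma}

\begin{proof}
The map $u$ is a bounded distance from a continuous equivariant map, which proves the last statement. The limit exists by subadditivity. Take $\phi_0=\phi$. By (F1), $P$ is the closed convex hull of the vectors $z/n$ such that $n>0$ and $\tilde f^nx=zx$ for some $x$. So the limit is at least $\max_P\eta$. Proposition \ref{prop:stash}(ii), applied to a set $U$ that maps onto $S$, shows that $u(\tilde f^nx)-u(x)$ stays a bounded distance from $nP$. This gives the reverse inequality.
\end{proof}

The next argument is a version of the familiar way of bounding distance using an infinite cyclic cover, as in \cite{Kak}. See \cite{LPSW} for a related inequality for homeomorphisms of the torus.

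\begin{proposition}\label{prop:width}
If $d=1$, then $\ell_{\AC}(\phi)$ is at most the length $|P|$ of the interval $P$. If $\calF$ is fully-punctured, then $\ell_\calA(\phi)=\ell_{\AC}(\phi)$.
\end{proposition}

\begin{proof}
Take $u$ continuous, and let $u_0\colon S\to\RR/\ZZ$ be the induced map. The function $h=u\circ\tilde f^n-u$ descends to $S$. By Lemma \ref{lem:rotation}, there are integers $c$ and $k=n|P|+o(n)$ with $0<h-c<k$. Define maps to $\RR/\ZZ$ by
\[
u_j=u_0+\frac jk(h-c),\qquad j=0,\dots,k.
\]
Then $u_k=u_0\circ f^n$, and consecutive maps agree nowhere. By compactness, there is an open interval $I\subset\RR/\ZZ$ such that $u_j^{-1}(I)$ and $u_{j+1}^{-1}(I)$ are disjoint for all $j$.

Each $u_j^{-1}(I)$ contains a regular level set of a smooth approximation of $u_j$. This level set is dual to $\xi\ne0$, so it has a component $\alpha_j$ that is nonzero in $H_1(S,\partial S)$. Such a component is a vertex of $\AC(S)$. We may take $\alpha_k=f^{-n}(\alpha_0)$. Hence $n\ell_{\AC}(\phi)\le d_{\AC}(\alpha_0,\alpha_k)\le k$, which proves the first statement.

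If $\calF$ is fully-punctured, send each vertex of $\AC(S)$ to the projection of a saddle connection in one of its flat geodesics. By Lemma \ref{lem:cross}, the result is a simple arc, and disjoint vertices go to equal or disjoint arcs. This 1-Lipschitz map $\AC(S)\to\calA(S)$ fixes the $f$-orbit of a simple saddle connection, so $\ell_\calA\le\ell_{\AC}$. The reverse inequality holds because $\calA(S)\subset\AC(S)$.
\end{proof}

\subsection{A four-holed sphere}

\begin{proof}[Proof of Theorem \ref{thm:pointwise}]
The two weak inequalities follow from Proposition \ref{prop:width} and \eqref{eq:ratio}.

For the example, let $\inter(S)$ be the quotient of $\RR^2-\ZZ^2$ by the maps $x\mapsto\pm x+2z$, $z\in\ZZ^2$. Consider the maps induced by
\[
B=\begin{pmatrix}3&2\\2&1\end{pmatrix},\qquad f=B^2=\begin{pmatrix}2&1\\1&1\end{pmatrix}^3.
\]
The map $f$ is the cube of the braid $\sigma_1\sigma_2^{-1}$, and its face is fully-punctured. That braid has asymptotic translation length $2/3$ in the arc complex; this is the value $\mu_1(0)=8/3$ in \cite[Theorem 1.6]{St}. So the class $\phi$ of $f$ has $\ell_\calA(\phi)=2$. Since $B$ is the identity modulo 2, it fixes every puncture, and $f$ acts trivially on $H^1(S)$.

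Let $a$ be the arc given by one side of the triangle with vertices $(0,0)$, $(1,0)$, $(1,1)$. Its direction $v$ is $(1,0)$, $(0,1)$ or $(1,1)$, and in each case $|\det(v,Bv)|=2$. The preimages of $a$ and $Ba$ in the torus $\RR^2/2\ZZ^2$ therefore close up to geodesics meeting in exactly two points. These are the two common punctures, so $a$ and $Ba$ are disjoint.

The arcs $B^ja$ all join the same two punctures, so they are dual to the same class $\xi_a\in H^1(S;\ZZ)$. On the cyclic cover of $\xi_a$, let $u_j$ be an equivariant integer-valued function that jumps by 1 across the lifts of $B^ja$. The disjoint arcs $B^ja$ and $B^{j+1}a$ cut $S$ into two pieces, so $u_{j+1}-u_j$ takes two consecutive values off the arcs. Up to a constant, $u_{2n}=u_0\circ\tilde f^{-n}$. Thus $u_0\circ\tilde f^n-u_0$ has oscillation at most $2n$ off the arcs. By Lemma \ref{lem:rotation}, the rotation interval of $\xi_a$ has length at most 2. By Proposition \ref{prop:width}, its length is exactly 2. Now \eqref{eq:ratio} gives $\mu_1^\calA(\omega)=g(\omega)$ on the slice of $\xi_a$.

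Let $\xi_1,\xi_2$ be dual to the horizontal and vertical sides, oriented so that $\xi_1+\xi_2$ is dual to the third side. Evaluating on loops around $(0,0)$ and $(1,1)$ shows that $\xi=(\xi_1,\xi_2)$ maps onto $\ZZ^2$. On its rotation set $P\subset\RR^2$, each of the functions $x$, $y$ and $x+y$ varies by at most 2. A strip $s\le x+y\le s+2$ meets $[0,2]^2$ in area at most 3, so $\vol(P)\le3$. Since $\vartheta(P)\ge1$, formula \eqref{eq:ratio} gives $\mu_2^\calA(\omega)/g(\omega)\ge2/\sqrt3>1$.
\end{proof}

\subsection{A torus with a cubical rotation set}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We construct a monodromy with $P=[-1,1]^d$ and then apply Lemma \ref{lem:cube}.

\setcounter{step}{0}
\begin{step}[The monodromy and the cover]
Let $k=2^d$, and list the elements of $\{0,1\}^d$ as $a_i$, $i\in\ZZ/k$. Let $\inter(S)$ be the quotient of $\RR^2-\ZZ^2$ by the lattice $\{(x,y)\in\ZZ^2:x+y\equiv0\bmod k\}$. It consists of $k$ unit squares, and square $i+1$ lies both to the right of and above square $i$. The shears
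\[
A=\begin{pmatrix}1&2k\\0&1\end{pmatrix},\qquad A'=\begin{pmatrix}1&0\\2k&1\end{pmatrix}
\]
act as double Dehn twists in the unique horizontal and vertical cylinders. The product $f=A'A$ has trace greater than 2. So it is pseudo-Anosov on $S$, and its face is fully-punctured.

Build a $\ZZ^d$-cover from squares $(i,z)\in\ZZ/k\times\ZZ^d$. Place $(i+1,z)$ to the right of $(i,z)$, and $(i+1,z+a_i-a_{i+1})$ above it. The horizontal cylinders $H_z$ are the level sets of $z$, and the vertical cylinders $H'_w$ are the level sets of $w=z+a_i$. All have circumference $k$. The cylinders $H_z$ and $H'_w$ share a square exactly when $w-z\in\{0,1\}^d$, so the cover is connected. Lift $A$ and $A'$ by twisting in every cylinder. These lifts commute with the deck group; let $\tilde f$ be their composition.
\end{step}

\begin{step}[The rotation set]
Use the coordinate $z$ as the map $u$ in Lemma \ref{lem:rotation}. The first shear preserves $z$ and the second preserves $w$, so $\tilde f$ changes $z$ by an element of $\{-1,0,1\}^d$. Hence $P\subset[-1,1]^d$.

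Conversely, fix $a,a'\in\{0,1\}^d$, and take a segment of positive slope crossing $H_z$ from bottom to top. Its image under the first shear has positive slope and horizontal extent greater than $2k$, so part of it crosses $H'_{z+a}$ from left to right. In the same way, the image of that part under the second shear contains a segment of positive slope crossing $H_{z+a-a'}$ from bottom to top. By induction, $\tilde f^n(H_0)$ meets $H_{n(a-a')}$. So $a-a'\in P$, and $P=[-1,1]^d$.
\end{step}

\begin{step}[Failure of convexity]
We now have $C^*=\{(x,s):|x_i|\le s\text{ for all }i\}$. For small $|t|$, let $\omega_t\in\Omega$ be the normalization of the class $(x,s)\mapsto s+t(x_1+\dots+x_d)$. The Thurston norm is linear on $C$, so $\omega_t$ is smooth in $t$. The polytope $P_{\omega_t}$ is affinely equivalent to $Z_t$, and therefore
\[
g(\omega_t)=V(\omega_t)^{1/d}\,\vartheta(Z_t)^{-1/d}.
\]
Dividing $C^*$ into simplicial cones shows that $V$ is a rational function, smooth on $\inter(\Omega)$.

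If $g$ were convex, it would have a supporting affine function $l$ at $\omega_0$. Then $l\le g\le V^{1/d}$, with equality throughout at $\omega_0$. So $l$ would be tangent to $V^{1/d}$ there, and $V(\omega_t)^{1/d}-g(\omega_t)=O(t^2)$. This gives $\vartheta(Z_t)=1+O(t^2)$, contradicting Lemma \ref{lem:cube}.\qedhere
\end{step}
\end{proof}

\end{document}
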